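\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb}
\usepackage{tikz}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bzero}{\mathbf{0}}
\newcommand{\om}{\omega}
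\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\mahler}{\mathsf{m}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\df}{\mathsf{D}_f}

\begin{document}

\title{Lozenge tilings as a principal algebraic $\ZZ^2$-action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Uniformly random lozenge tilings of the plane have the same entropy as the principal algebraic $\ZZ^2$-action defined by $1+x+y$, and their surface tension is given by the decimation limit of this polynomial. We prove that the two systems are isomorphic by an explicit linear formula. Applying the singular convolution operator $(xy-1)/(1+x+y)$ to the height function of a tiling, and reducing modulo one, gives a map that is one-to-one almost everywhere and sends the tiling measure to Haar measure. Thus random lozenge tilings form a compact abelian group, up to a null set. The same formula preserves the entropy of every invariant measure on tilings.
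\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Put $\bs_0=(0,0)$, $\bs_1=(1,0)$, and $\bs_2=(0,1)$. Throughout, indices from $\{0,1,2\}$ are read modulo $3$. Let $f(x,y)=1+x+y$ and $\TT=\RR/\ZZ$, and consider the compact group
\[
 X_f:=\bigl\{\theta\in\TT^{\ZZ^2}:\theta_{\bn}+\theta_{\bn+\bs_1}+\theta_{\bn+\bs_2}=0\text{ for all }\bn\in\ZZ^2\bigr\}.
\]
The shift $(\sigma^{\bn}\theta)_{\bfm}=\theta_{\bfm+\bn}$ restricts to the \emph{principal algebraic action} $\alpha_f$ on $X_f$. Its entropy is the logarithmic Mahler measure $\mahler(f)\approx0.3230$, and Haar measure $\mu_f$ is its only measure of maximal entropy (see \cite{LSW} or \cite[\S\S18--20]{SchmidtBook}).

The same three vectors define a model from statistical physics. Take a red and a black copy of $\ZZ^2$, and join each red vertex $\bfm$ to the black vertex $\bfm-\bs_j$ by an edge of \emph{type} $j$, for $j=0,1,2$. The result is the hexagonal lattice $\cH$. Its perfect matchings, whose edges are called \emph{dimers}, are the same thing as lozenge tilings of the plane. Recording the type of the dimer at each red vertex identifies the set of tilings with the shift of finite type
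\[
 \Omega:=\bigl\{\om\in\{0,1,2\}^{\ZZ^2}:\ \bfm\mapsto\bfm-\bs_{\om_{\bfm}}\text{ is a bijection of }\ZZ^2\bigr\}.
\]
This shift has a unique measure of maximal entropy $\mu$, which is mixing, and its entropy is again $\mahler(f)$ \cite{Kenyon,Sheffield,KOS}.

Such coincidences between solvable lattice models and algebraic actions have been known since the work of Burton and Pemantle \cite{BP} on spanning trees and dominoes, and were studied further by Solomyak \cite{Solomyak}. Arzhakova, Lind, Schmidt, and Verbitskiy \cite{ALSV} found a finer one. They attach to every Laurent polynomial a concave function on its Newton polytope, the decimation limit. For our $f$ this function $\df(r,s)$ is the entropy of tilings in which the dimers of types $1$ and $2$ have frequencies $r$ and $s$. These are equalities between numbers, and they leave open whether a tiling has anything to do with a point of $X_f$. We show here that, up to null sets, tilings and points of $X_f$ are the same objects.

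For $\om\in\Omega$ let $a_j(\bfm)$ be $1$ if $\om_{\bfm}=j$ and $0$ otherwise, and put
\begin{equation}\label{eqn:v}
 v(\bn):=a_1(\bn+\bs_1)-a_2(\bn)\in\{-1,0,1\}.
\end{equation}
In \S\ref{sec:coding} we attach to every invariant probability measure $\nu$ on $\Omega$ a canonical square-integrable real field $t(\bn)=t(\sigma^{\bn}\om)$ that solves
\begin{equation}\label{eqn:t}
 t(\bn)+t(\bn+\bs_1)+t(\bn+\bs_2)=v(\bn).
\end{equation}
When $\nu=\mu$ there is only one stationary solution with $t(\bzero)\in L^2(\mu)$. Since $v$ takes integer values,
\[
 \pi(\om):=\bigl(t(\bn)\bmod 1\bigr)_{\bn\in\ZZ^2}
\]
lies in $X_f$, and $\pi$ commutes with the shifts.

The map is easiest to remember in terms of heights. Let $x$ and $y$ act on functions on $\ZZ^2$ as the shifts by $\bs_1$ and $\bs_2$. The \emph{height function} $H$ of a tiling is determined, up to a constant, by $a_1-\frac13=(y-1)H$ and $a_2-\frac13=(1-x)H$. Then $v=(xy-1)H$, so that
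\[
 \pi(\om)=\frac{xy-1}{1+x+y}\,H\pmod 1 .
\]

\begin{theorem}\label{thm:main}
The map $\pi$ is one-to-one on a set of full $\mu$-measure, and $\pi_*\mu=\mu_f$. Hence $\pi$ is an isomorphism from $(\Omega,\mu,\sigma)$ to $(X_f,\mu_f,\alpha_f)$.
\end{theorem}

Three ideas go into the proof. If two tilings have the same image, then their difference splits into three divergence-free integer flows, one for each color in the $3$-coloring of the black vertices. A quadratic identity, combined with a pointwise inequality that depends on integrality, shows that the flow lines of different colors can touch but never cross. Finally, the connectedness of the spanning trees attached to a random tiling, together with the symmetry among the colors, rules out flow lines altogether.

The theorem gives exact distributional identities for the dimer model.

\begin{corollary}\label{cor:basis}
Under $\mu$ the fractional parts of $t(k,0)$, for $k\in\ZZ$, are independent and uniformly distributed. More generally, as $g=\sum_{\bn}\widehat g(\bn)x^{n_1}y^{n_2}$ runs through representatives of $\ZZ[x^{\pm1},y^{\pm1}]/\langle f\rangle$, the functions
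\[
 \exp\Bigl(2\pi i\sum_{\bn}\widehat g(\bn)\,t(\bn)\Bigr)
\]
form an orthonormal basis of $L^2(\mu)$.
\end{corollary}

It also reveals symmetries that cannot be seen in the tilings themselves. Let $\Lambda=\{\bn\in\ZZ^2:n_1\equiv n_2\bmod 3\}$, a lattice of index three.

\begin{corollary}\label{cor:group}
Up to a null set, $\Omega$ is a compact abelian group with Haar measure $\mu$, on which $\ZZ^2$ acts by automorphisms. In particular, there is a free $\mu$-preserving action of $\TT^2$ on tilings that commutes with the translations in $\Lambda$.
\end{corollary}

Our last result gives every value of the decimation limit a dynamical meaning. For $(r,s)$ in the interior of the Newton polytope of $f$, let $\mu_{r,s}$ be the ergodic Gibbs measure on $\Omega$ in which the dimers of types $1$ and $2$ have frequencies $r$ and $s$. Its entropy is $\df(r,s)$ \cite{KOS,ALSV}.

\begin{theorem}\label{thm:entropy}
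For every invariant probability measure $\nu$ on $\Omega$ we have that $\h(\pi_*\nu)=\h(\nu)$. In particular, $\pi_*\mu_{r,s}$ is an ergodic $\alpha_f$-invariant measure of entropy $\df(r,s)$.
\end{theorem}

\section{Examples}\label{sec:examples}

For $\bn\in\ZZ^2$ put $\chi(\bn)=n_2-n_1\bmod 3$. The kernel of $\chi$ is $\Lambda$, and
\begin{equation}\label{eqn:color}
 \chi(\bfm-\bs_j)=\chi(\bfm)+j .
\end{equation}

\begin{example}
The three constant tilings $\om\equiv0$, $\om\equiv 1$, and $\om\equiv2$ have $v\equiv0$, $v\equiv1$, and $v\equiv-1$. So $t$ is constant, with value $0$, $\frac13$, and $-\frac13$ respectively. The images of these tilings are exactly the three fixed points of $\alpha_f$.
\end{example}

\begin{example}\label{exam:periodic}
For $i=0,1,2$ the formula $\om_{\bfm}=\chi(\bfm)+i$ defines a tiling, and \eqref{eqn:v} gives $v\equiv0$. The uniform measure on these three tilings is ergodic, but $\pi$ collapses it to a point. Thus injectivity must use some property of $\mu$.
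\end{example}

\begin{example}\label{exam:flip}
Rotating three dimers around a hexagon changes $H$ by $\pm1$ at one site. Formally, this adds to $t$ the sequence of Fourier coefficients of $(xy-1)/f$, up to sign, reflection, and translation. On the unit torus this function is bounded, but it is discontinuous at the two zeros of $f$. Its coefficients are therefore square-summable but not summable, and this is why we define $\pi$ only almost everywhere.
\end{example}

\begin{remark}
Coding an algebraic action by convolving integer sequences with a homoclinic point is a standard method; see \cite{ES}. The closest earlier result we know is that of Schmidt and Verbitskiy \cite{SV}, who used summable homoclinic points to map the abelian sandpile model onto the harmonic model with no loss of entropy. They did not determine whether their maps are one-to-one. The action $\alpha_f$ is Bernoulli \cite{RS}, so the mere existence of an isomorphism with $(\Omega,\mu,\sigma)$ amounts to the Bernoulli property of $\mu$. That route provides no formula.

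For a finite planar graph, the corresponding problem is to compare matchings with the cokernel of the Kasteleyn matrix, as in Kuperberg \cite{Kuperberg}. Our choice of $v$ was suggested by the rotor-router action of a sandpile group on spanning trees \cite{HLMPPW}. The use of three colors goes back to Tutte \cite{Tutte}, and its relation to sandpile groups is developed in \cite{KLT}.
\end{remark}

\section{The coding map}\label{sec:coding}

The condition for $\om$ to be a tiling is that
\begin{equation}\label{eqn:tiling}
 \sum_j a_j(\bfm)=1\qquad\text{and}\qquad\sum_j a_j(\bn+\bs_j)=1
\end{equation}
for all $\bfm$ and $\bn$. Let $\nu$ be an invariant probability measure on $\Omega$, and let $U_jF=F\circ\sigma^{\bs_j}$ for $F\in L^2(\nu)$. When the argument of a field such as $a_j$ or $v$ is omitted, we mean its value at $\bzero$, regarded as a function of $\om$. Each $F\in L^2(\nu)$ has a spectral measure $\rho_F$ for $(U_1,U_2)$ on the torus $\SSS^2=\{(x,y):|x|=|y|=1\}$.

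Put $\zeta=e^{2\pi i/3}$. The zeros of $f$ on $\SSS^2$ are $(\zeta,\zeta^2)$ and $(\zeta^2,\zeta)$. Together with $(1,1)$, they are the characters of $\ZZ^2$ that are trivial on $\Lambda$. For $\varepsilon>0$ let $w_\varepsilon(\bk)$ denote the Fourier coefficients of $\overline f/(|f|^2+\varepsilon)$, which are real and summable.

\begin{proposition}\label{prop:coding}
The limit
\[
 t:=\lim_{\varepsilon\to0}\ \sum_{\bk\in\ZZ^2}w_\varepsilon(\bk)\,v(\bk)
\]
exists in $L^2(\nu)$, and $t(\bn):=t\circ\sigma^{\bn}$ satisfies \eqref{eqn:t}. If $\nu$ is ergodic under $\Lambda$, then no other element of $L^2(\nu)$ does so.
\end{proposition}

\begin{proof}
Subtracting the two equations in \eqref{eqn:tiling} gives $(U_1-1)a_1+(U_2-1)a_2=0$. Since $v=U_1a_1-a_2$, it follows that $(U_1-1)v=(1-U_1U_2)a_2$. Hence
\[
 |x-1|^2\,d\rho_v=|1-xy|^2\,d\rho_{a_2}.
\]
At both zeros of $f$ we have $x\ne1$ and $xy=1$, so $\rho_v$ gives them no mass. The real differential of $f\colon\SSS^2\to\mathbb{C}$ is invertible at these points, so that $|1-xy|/|f|$ is bounded. Therefore $\int|f|^{-2}\,d\rho_v<\infty$. The existence of $t$ and the equation $f(U_1,U_2)t=v$ now follow from the spectral theorem and dominated convergence.

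The difference of two solutions has its spectral measure on the zeros of $f$, and so is invariant under $\Lambda$. If it is a constant $c$, then $3c=0$.
\end{proof}

\section{Three spanning trees}\label{sec:trees}

Let $\bar\bs=(\frac13,\frac13)$. Draw the black vertex $\bn$ at the point $\bn$, and the red vertex $\bfm$ at the point $\bfm-\bar\bs$. Up to a linear map this is the usual picture of $\cH$, and around every vertex the edges of types $0,1,2$ occur in counterclockwise order. Call $\chi(\bn)$ the \emph{color} of the black vertex $\bn$. By \eqref{eqn:color}, every red vertex has one neighbor of each color.

The vectors $\bu_j=3(\bs_j-\bar\bs)$ are $(-1,-1)$, $(2,-1)$, and $(-1,2)$. They generate $\Lambda$ and have sum zero. Let $\cT_c$ be the directed triangular lattice whose vertices are the black vertices of color $c$, and whose edges are the segments from $\bn$ to $\bn+\bu_j$. Such a segment follows the edge of type $j$ to the red vertex $\bn+\bs_j$, and then crosses a hexagon. Every red vertex lies on exactly one edge of $\cT_c$. Every triangle of $\cT_c$ contains exactly one black vertex, which is adjacent to the three red vertices on its sides. So the graph $\cH_c$, obtained from $\cH$ by deleting the black vertices of color $c$, is the planar dual of $\cT_c$ with a red vertex placed on each edge.

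Given $\om\in\Omega$, let $T_c(\om)$ consist of those edges of $\cT_c$ that begin with a dimer of $\om$. Exactly one edge of $T_c(\om)$ leaves each vertex. This is the Temperley correspondence of Kenyon, Propp, and Wilson \cite{KPW}. We include proofs of the two facts about it that we need.

\begin{lemma}\label{lem:acyclic}
For every $\om\in\Omega$ the graph $T_c(\om)$ has no cycle.
\end{lemma}

\begin{proof}
A cycle would be directed, and the vertices of $\cH$ on it would be matched among themselves. The same would then hold for the vertices of $\cH$ inside it. If the cycle has $V$ vertices, $E$ edges, and $F$ triangles of $\cT_c$ in its interior, this says that $V+F=E$. But $V-E+F=1$ by Euler's formula.
\end{proof}

\begin{proposition}\label{prop:connected}
For $\mu$-almost every $\om$ the graphs $T_0(\om)$, $T_1(\om)$, and $T_2(\om)$ are connected.
\end{proposition}

\begin{proof}
For large $L$, choose uniformly at random a spanning tree of $\cT_0/L\Lambda$ that is directed towards a root, the root being allowed to vary. Record at each vertex its outgoing edge, or a special symbol at the root, and lift this configuration to $\Lambda$. Let $\tau$ be a weak limit point of the resulting $\Lambda$-invariant measures. Then $\tau$-almost surely there is no root and no cycle.

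We first show that the forest is $\tau$-almost surely connected. Fix $\bn,\bn'\in\Lambda$ and $\varepsilon>0$. The random walk with steps $\bu_j$ is irreducible and recurrent. So there is an $R$ such that, with probability at least $1-\varepsilon$, the walk from either of these vertices visits the other within $R$ steps. Generate the tree in $\cT_0/L\Lambda$, given its root, by Wilson's algorithm \cite{Wilson}, starting with $\bn$ and then $\bn'$. With probability at least $1-\varepsilon$, the branch from $\bn'$ has at most $R$ edges before it meets the branch from $\bn$. The law of the tree does not depend on the order used in the algorithm, so the same holds with $\bn$ and $\bn'$ exchanged. With probability at least $1-2\varepsilon$, then, both branches reach their meeting point within $R$ steps. For large $L$ the same is true of their lifts. This is a cylinder event, so the bound passes to $\tau$, and $\varepsilon$ is arbitrary.

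Next we bound the entropy of $\tau$. The symbol of the Laplacian of $\cT_0$ is
\[
 g=3-x^{-1}y^{-1}-x^2y^{-1}-x^{-1}y^2=-\frac{f(x,y)\,f(\zeta x,\zeta^2y)\,f(\zeta^2x,\zeta y)}{xy},
\]
so that $\mahler(g)=3\mahler(f)$. By the matrix-tree theorem, the number $Z_L$ of rooted trees is the product of $g(\xi)$ over the nontrivial characters $\xi$ of $\Lambda/L\Lambda$. On the dual torus of $\Lambda$ we have $|g(\xi)|\ge\Re g(\xi)\ge C\operatorname{dist}(\xi,1)^2$ for some $C>0$. Hence $L^{-2}\log Z_L\to3\mahler(f)$. Since $\Lambda/L\Lambda$ is covered by $\lceil L/k\rceil^2$ translates of a $k\times k$ box, $\log Z_L$ is at most $\lceil L/k\rceil^2$ times the Shannon entropy of the configuration in such a box. Letting $L\to\infty$ and then $k\to\infty$ shows that $\tau$ has $\Lambda$-entropy at least $3\mahler(f)$.

Now let $T$ be a $\tau$-typical tree, and let $T^\dagger$ consist of the dual edges that $T$ does not cross. A cycle or a doubly infinite path in $T^\dagger$ would disconnect $T$, and a finite component of $T^\dagger$ would be surrounded by a cycle of $T$. So each vertex of $T^\dagger$ starts a unique infinite simple path in $T^\dagger$, and each edge of $T^\dagger$ is the first edge of exactly one such path. Match every black vertex with the red vertex on its outgoing edge in $T$ or in $T^\dagger$. This gives a tiling $\om$ with $T_0(\om)=T$.

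We have constructed a $\Lambda$-invariant measure on $\Omega$, with $\Lambda$-entropy at least $3\mahler(f)$, for which $T_0$ is connected. The average of its three translates is invariant under $\ZZ^2$ and has entropy at least $\mahler(f)$, so it equals $\mu$. Thus $T_0$ is connected with $\mu$-probability at least $\frac13$. Since $\mu$ is mixing, this probability is $1$. Translations permute the colors transitively, which completes the proof.
\end{proof}

\section{Splittings and strands}\label{sec:strands}

Let $\om$ and $\om'$ be tilings. We use primes for quantities attached to $\om'$, and put $b_j=a_j-a_j'$.

\begin{definition}
A \emph{splitting} of $(\om,\om')$ is a triple $D$ of functions $D_j\colon\ZZ^2\to\ZZ$ such that, for all $j$, $\bfm$, and $\bn$,
\begin{gather}
 D_{j-1}(\bfm)-D_{j+1}(\bfm)=b_j(\bfm),\label{eqn:red}\\
 \sum_jD_{j-1}(\bn+\bs_j)=\sum_jD_{j+1}(\bn+\bs_j)=0.\label{eqn:black}
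\end{gather}
\end{definition}

The two sums in \eqref{eqn:black} are equal as soon as \eqref{eqn:red} holds, by \eqref{eqn:tiling}. If $\pi(\om)=\pi(\om')$, then
\begin{equation}\label{eqn:D}
 D_0=t-t',\qquad D_1=D_0+b_2,\qquad D_2=D_0-b_1
\end{equation}
is a splitting. Indeed, these functions are integer-valued, \eqref{eqn:red} is immediate, and the second sum in \eqref{eqn:black} equals $v(\bn)-v'(\bn)+b_2(\bn)-b_1(\bn+\bs_1)=0$.

A splitting defines a flow $J_c$ on $\cH$ for each color $c$. At a red vertex $\bfm$ put $i=c-\chi(\bfm)$. Let $J_c$ send $D_i(\bfm)$ units out of $\bfm$ along the edge of type $i+1$, send $-D_i(\bfm)$ units along the edge of type $i-1$, and send nothing along the edge of type $i$. Then $J_c$ is supported on $\cH_c$, and it is divergence-free by \eqref{eqn:black}. By \eqref{eqn:red}, the total flow out of $\bfm$ along the edge of type $j$ is $b_j(\bfm)$.

We now introduce a quantity that plays the role of an intersection number for these flows. At a black vertex $\bn$ put
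\[
 A_j=D_{j-1}(\bn+\bs_j),\qquad B_j=D_{j+1}(\bn+\bs_j),\qquad\beta_j(\bn)=A_j-B_j=b_j(\bn+\bs_j).
\]
Define
\[
 Q(\bfm)=\sum_jD_j(\bfm)D_{j+1}(\bfm)\qquad\text{and}\qquad W(\bn)=A_0B_1-A_1B_0 .
\]
Since $\sum A_j=\sum B_j=0$, we have $W(\bn)=A_kB_{k+1}-A_{k+1}B_k$ for every $k$. Call an edge \emph{free} if it is a dimer of neither tiling. If the edge of type $k$ at $\bn$ is free, then $A_k=B_k$, and so $W(\bn)=-B_k\beta_{k+1}(\bn)$. Either there is just one free edge at $\bn$, or there are two and all $\beta_j(\bn)$ vanish. In both cases $W(\bn)$ is the sum of $-B_k\beta_{k+1}(\bn)$ over the free edges at $\bn$. Moving each of these terms to the red end of its edge leads to
\begin{equation}\label{eqn:E}
 E(\bfm):=Q(\bfm)-\sum_{k\text{ free at }\bfm}D_{k+1}(\bfm)\,\beta_{k+1}(\bfm-\bs_k).
\end{equation}

\begin{lemma}\label{lem:local}
We have that $E(\bfm)\ge0$. If $E(\bfm)=0$, then one of the following holds, where in \textup{(b)} and \textup{(c)} we write $k$ for the type of the free edge at $\bfm$.
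\begin{enumerate}
\item[(a)] $\om_{\bfm}=\om'_{\bfm}$, and all $D_j(\bfm)$ vanish.
\item[(b)] $\om_{\bfm}\ne\om'_{\bfm}$, $D_k(\bfm)=\pm1$, and $D_{k+1}(\bfm)=D_{k-1}(\bfm)=0$.
\item[(c)] $\om_{\bfm}\ne\om'_{\bfm}$, $D_k(\bfm)=0$, and $D_{k+1}(\bfm)=D_{k-1}(\bfm)=\pm1$. Moreover, at the black vertex $\bfm-\bs_k$ the dimer of $\om$ has type $\om'_{\bfm}$, and the dimer of $\om'$ has type $\om_{\bfm}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\om_{\bfm}=\om'_{\bfm}$, then by \eqref{eqn:red} the $D_j(\bfm)$ have a common value $d$. Hence $E(\bfm)\ge3d^2-2|d|$, which is positive unless $d=0$.

Otherwise put $\epsilon=b_{k+1}(\bfm)=\pm1$ and $\beta=\beta_{k+1}(\bfm-\bs_k)\in\{-1,0,1\}$. By \eqref{eqn:red} there is an integer $d$ with $D_{k\pm1}(\bfm)=d$ and $D_k(\bfm)=d+\epsilon$. Then
\[
 E(\bfm)=3d^2+d(2\epsilon-\beta)\ge3d^2-3|d|\ge0 .
\]
Equality forces either $d=0$, which is (b), or $d=\beta=-\epsilon$. In the latter case $\beta_j(\bfm-\bs_k)=-b_j(\bfm)$ for all $j$, which is (c).
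\end{proof}

Call a splitting \emph{tight} if $E$ vanishes identically. The next lemma, a discrete form of the div--curl identity, will show that $E$ has mean zero.

\begin{lemma}\label{lem:divcurl}
Let $U$ be an orthogonal representation of $\ZZ^2$ on a separable real Hilbert space, and put $U_j=U^{\bs_j}$. Suppose that $D_0,D_1,D_2$ are orthogonal to all $\Lambda$-invariant vectors, and that $\sum_jU_jD_{j-1}=\sum_jU_jD_{j+1}=0$. Then
\[
 \sum_j\langle D_j,D_{j+1}\rangle+\langle D_2,U_1D_2\rangle-\langle U_1D_0,D_1\rangle=0 .
\]
\end{lemma}

\begin{proof}
Complexify, and write the space as a direct integral over $\SSS^2$, in which $U_j$ is multiplication by $x_j$, where $(x_0,x_1,x_2)=(1,x,y)$. In almost every fiber, $(D_0,D_1,D_2)$ satisfies the two linear equations with coefficient vectors $(x_1,x_2,x_0)$ and $(x_2,x_0,x_1)$. Up to sign, the cross product of these vectors has entries $d_j=x_j^2-x_{j+1}x_{j-1}$. It vanishes only at the three characters that are trivial on $\Lambda$, and by hypothesis those fibers contribute nothing. In the other fibers $D_j=d_jG$ for some vector $G$. So it suffices to show that
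\begin{equation}\label{eqn:symbol}
 \Re\Bigl(\sum_jd_j\overline{d}_{j+1}+x_0\overline{x}_1|d_2|^2-x_1\overline{x}_0\,d_0\overline{d}_1\Bigr)=0 .
\end{equation}
This expression does not change when all $x_j$ are multiplied by the same number of modulus one. We may therefore assume that $x_0x_1x_2=1$, so that $d_j=x_j^2-\overline{x}_j$. For $\{j,k,l\}=\{0,1,2\}$ put $C_l=\Re(x_j\overline{x}_k)$ and $C_l'=\Re(x_j^2\overline{x}_k^2)$. Expanding gives
\begin{align*}
 \Re(d_j\overline{d}_k)&=C_l'+C_l-C_j-C_k,\\
 \Re(x_0\overline{x}_1)\,|d_2|^2&=2C_2-C_0'-C_1',\\
 \Re(x_1\overline{x}_0\,d_0\overline{d}_1)&=C_2'+C_2-C_0-C_1,
\end{align*}
and \eqref{eqn:symbol} follows.
\end{proof}

We turn to the geometry of a tight splitting. By Lemma \ref{lem:local}, each dimer that belongs to only one of the tilings carries one unit of exactly one flow. This unit runs from red to black on dimers of $\om$, and from black to red on dimers of $\om'$. The only other edges that carry flow are the free edges in case (c). We call these \emph{contacts}. Each contact carries one unit of each of two flows, in opposite directions.

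Thus $J_c$ takes only the values $0$ and $\pm1$. Since $\cH$ has degree three, its support is a disjoint union of oriented simple cycles and doubly infinite paths. We call these the \emph{strands} of color $c$. If $\om\ne\om'$, then there is at least one strand. Strands of different colors meet only along contacts.

Consider a contact of type $k$, with red end $\bfm$ and black end $\bn$, and put $p=\om_{\bfm}$ and $q=\om'_{\bfm}$. By (c) and conservation of flow, the two strands through it are as follows.
\begin{itemize}
\item The \emph{$\om$-strand} has color $\chi(\bfm)+q$. It enters $\bn$ along a dimer of $\om$, moves to $\bfm$, and leaves along a dimer of $\om$.
\item The \emph{$\om'$-strand} has color $\chi(\bfm)+p$. It enters $\bfm$ along a dimer of $\om'$, moves to $\bn$, and leaves along a dimer of $\om'$.
\end{itemize}
The two dimers of $\om$ have type $q$ at $\bn$ and type $p$ at $\bfm$. Looking from $\bn$ to $\bfm$, both lie on the right if $p=k+1$, and both lie on the left if $p=k-1$. The two dimers of $\om'$ lie on the other side. So the strands touch without crossing, as shown in Figure \ref{fig:contact}. We push them slightly apart at every contact, and from now on regard the strands as a locally finite family of disjoint simple curves.

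\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.2]
 \draw[very thick] (0,1)--(0.87,1.5) node[right]{$\om$};
 \draw[very thick] (0,0)--(0.87,-0.5) node[right]{$\om$};
 \draw[very thick,dashed] (0,1)--(-0.87,1.5) node[left]{$\om'$};
 \draw[very thick,dashed] (0,0)--(-0.87,-0.5) node[left]{$\om'$};
 \draw (0,0)--(0,1);
 \draw[->,rounded corners] (0.9,-0.28)--(0.2,0.12)--(0.2,0.88)--(0.9,1.28);
 \draw[->,rounded corners] (-0.9,1.28)--(-0.2,0.88)--(-0.2,0.12)--(-0.9,-0.28);
 \fill (0,0) circle (2pt) node[below=3pt]{$\bn$};
 \filldraw[fill=red] (0,1) circle (2pt) node[above=3pt]{$\bfm$};
 \node[right] at (0.3,0.5) {\small color $c$};
 \node[left] at (-0.3,0.5) {\small color $c-1$};
\end{tikzpicture}
\caption{The two strands at a contact with $p=k+1$}\label{fig:contact}
\end{figure}

\begin{lemma}\label{lem:strands}
The strands of a tight splitting have the following properties.
\begin{enumerate}
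\item Let $\Gamma$ be the $\om$-strand and $\Gamma'$ the $\om'$-strand of a contact, and let $\Gamma$ have color $c$. Either each lies to the left of the other and $\Gamma'$ has color $c-1$, or each lies to the right of the other and $\Gamma'$ has color $c+1$.
\item No strand is closed.
\item Let $\Gamma$ be a strand of color $c$. If $T_c(\om)$ is connected, then $\Gamma$ is the $\om'$-strand of some contact. If $T_c(\om')$ is connected, then $\Gamma$ is the $\om$-strand of some contact.
\end{enumerate}
\end{lemma}

\begin{proof}
The colors of $\Gamma'$ and $\Gamma$ differ by $p-q$. This equals $-1$ if $p=k+1$ and $+1$ if $p=k-1$, and (1) follows from the description above.

For the remaining statements, let $\Gamma$ be a strand of color $c$, viewed as a path in $\cH_c$. It has vertices of $\cT_c$ on both of its sides, since it crosses edges of $\cT_c$. Suppose that an edge of $T_c(\om)$ crosses $\Gamma$, necessarily at a red vertex $\bfm$. With $p=\om_{\bfm}$ we then have $c=\chi(\bfm)+p$ and $D_p(\bfm)\ne0$. So we are in case (c) of Lemma \ref{lem:local}, and $\Gamma$ is the $\om'$-strand of the contact at $\bfm$. The initial vertex of the crossing edge is the black end of the dimer of $\om$ at $\bfm$, and so lies on the $\om$-strand of this contact.

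If $\Gamma$ were closed, then by Lemma \ref{lem:acyclic} the path in $T_c(\om)$ from an interior vertex would eventually cross it outwards. By what we just showed, there would be another strand inside $\Gamma$, also closed. Repeating the argument would give infinitely many strands inside $\Gamma$, which is impossible. This proves (2).

If $T_c(\om)$ is connected, then it must cross $\Gamma$. This gives the first half of (3). The second half follows by exchanging $\om$ with $\om'$ and $D$ with $-D$.
\end{proof}

\section{The isomorphism}\label{sec:isomorphism}

Theorem \ref{thm:main} will follow from a criterion that makes no reference to entropy.

\begin{theorem}\label{thm:injective}
Let $\nu$ be an invariant probability measure on $\Omega$ that is ergodic under $\Lambda$, and suppose that each $T_c(\om)$ is connected for $\nu$-almost every $\om$. Then $\pi$ is one-to-one on a set of full $\nu$-measure.
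\end{theorem}

Fix such a $\nu$, and let $\{\nu_\theta:\theta\in X_f\}$ be its disintegration over $\pi$. Let
\[
 \lambda=\int\nu_\theta\times\nu_\theta\,d(\pi_*\nu)(\theta),
\]
an invariant measure on $\Omega\times\Omega$. We must show that $\om=\om'$ for $\lambda$-almost every pair. Such a pair has the splitting \eqref{eqn:D}, which depends equivariantly on the pair.

\begin{lemma}\label{lem:tight}
This splitting is $\lambda$-almost surely tight.
\end{lemma}

\begin{proof}
Each $D_j(\bzero)$ has the form $F(\om)-F(\om')$ with $F\in L^2(\nu)$. Since $\nu$ is ergodic under $\Lambda$, the averages of $D_j$ over large boxes in $\Lambda$ tend to $0$ in $L^2(\lambda)$. By the mean ergodic theorem, $D_j(\bzero)$ is orthogonal to the $\Lambda$-invariant functions. Lemma \ref{lem:divcurl} now says that $\int(Q(\bzero)+W(\bzero))\,d\lambda=0$. By \eqref{eqn:E} and invariance of $\lambda$, this integral equals $\int E(\bzero)\,d\lambda$. But $E\ge0$ by Lemma \ref{lem:local}.
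\end{proof}

By Lemma \ref{lem:strands}(2), all strands are doubly infinite. Call the components of the complement of their union \emph{regions}. The next step adapts an argument of Burton and Keane \cite{BK}.

\begin{lemma}\label{lem:regions}
Almost surely no region has three distinct strands in its boundary.
\end{lemma}

\begin{proof}
Such a region contains a \emph{tripod}, by which we mean three otherwise disjoint arcs leading from one point of the region to three distinct strands. Fix an integer $r\ge1$, and let $P$ be the probability that the open square $(0,r)^2$ contains a tripod. Divide $[0,Lr]^2$ into $L^2$ translates of this square, and choose a tripod in each one that contains any. The number $N$ of chosen tripods has expectation $PL^2$.

Every strand that meets $[0,Lr]^2$ also meets its boundary, so the number $S$ of these strands is $O(L)$. On each of them, contract to a point a compact arc containing all the feet of tripods that lie on it. We obtain a simple bipartite planar graph with at most $N+S$ vertices and with $3N$ edges. Hence $3N\le2(N+S)$, so that $N=O(L)$. Therefore $P=0$ for every $r$.
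\end{proof}

Since $J_c$ is divergence-free, there is a function $\phi_c$ on the faces of $\cH$, unique up to a constant, that increases by $1$ whenever we cross a strand of color $c$ from right to left. Let $[\phi_c]$ be its class in the vector space of real functions on the faces modulo bounded functions. Put
\[
 \Phi(\om,\om')=([\phi_0],[\phi_1],[\phi_2]).
\]
The splitting \eqref{eqn:D} is additive, so for tilings with the same image
\begin{equation}\label{eqn:cocycle}
 \Phi(\om,\om'')=\Phi(\om,\om')+\Phi(\om',\om'').
\end{equation}

\begin{lemma}\label{lem:missing}
For $\lambda$-almost every pair with $\om\ne\om'$, exactly one color $c$ has no strands. For this color $[\phi_c]=0$, while $[\phi_{c+1}]=-[\phi_{c-1}]\ne0$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a strand, say of color $e$. By Lemma \ref{lem:strands}(3), it is the $\om$-strand of a contact with a strand $\Gamma'$, and the $\om'$-strand of a contact with a strand $\Gamma''$. By Lemma \ref{lem:strands}(1),
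\begin{itemize}
\item $\Gamma'$ is on the left of $\Gamma$ with color $e-1$, or on the right with color $e+1$;
\item $\Gamma''$ is on the left of $\Gamma$ with color $e+1$, or on the right with color $e-1$.
\end{itemize}
If $\Gamma'$ and $\Gamma''$ were on the same side, they would have different colors. The region adjacent to $\Gamma$ on that side would then have three strands in its boundary, contrary to Lemma \ref{lem:regions}. So $\Gamma'$ and $\Gamma''$ are on opposite sides of $\Gamma$, and they have the same color.

Each strand separates the plane. Starting from one strand we therefore obtain distinct strands $\Gamma_i$, for $i\in\ZZ$, such that $\Gamma_i$ touches $\Gamma_{i+1}$ and the colors alternate between two values. By Lemma \ref{lem:regions}, the region $R_i$ between $\Gamma_i$ and $\Gamma_{i+1}$ has no other strand in its boundary. The union of all the $R_i$ and $\Gamma_i$ is then both open and closed, so it is the whole plane. Hence there are no other strands, and the third color $c$ does not occur.

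By Lemma \ref{lem:strands}(1), the region $R_i$ is to the left of both $\Gamma_i$ and $\Gamma_{i+1}$, or to the right of both. So as $i$ increases we cross all strands of one color from right to left, and all strands of the other color from left to right. On $R_i$, up to bounded errors, one of the functions $\phi_{c\pm1}$ thus equals $i/2$ and the other equals $-i/2$. The index $i$ takes all integer values, and varies by a bounded amount on each face of $\cH$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:injective}]
Let $P_c(\om)$ be the $\nu_{\pi(\om)}$-measure of the set of $\om'\ne\om$ for which the missing color of $(\om,\om')$ is $c$. Translations in $\Lambda$ preserve colors, so each $P_c$ is almost everywhere constant. Translation by $\bs_1$ permutes the colors cyclically, so the three constants have a common value $P$. It suffices to show that $P=0$.

Choose $\om$ according to $\nu$, and then choose $\om^0,\om^1,\om^2$ independently according to $\nu_{\pi(\om)}$. Any two of these four tilings have joint law $\lambda$. With probability $P^3$, the pair $(\om,\om^c)$ has missing color $c$ for each $c$. On this event Lemma \ref{lem:missing} gives nonzero classes $\psi_0,\psi_1,\psi_2$ such that
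\[
 \Phi(\om,\om^0)=(0,\psi_0,-\psi_0),\quad
 \Phi(\om,\om^1)=(-\psi_1,0,\psi_1),\quad
 \Phi(\om,\om^2)=(\psi_2,-\psi_2,0).
\]
By \eqref{eqn:cocycle} we have $\Phi(\om^1,\om^0)=(\psi_1,\psi_0,-\psi_0-\psi_1)$. Lemma \ref{lem:missing} applies to this pair too, so one of its entries vanishes. Hence $\psi_0+\psi_1=0$. In the same way $\psi_1+\psi_2=0$ and $\psi_2+\psi_0=0$. These three equations force $\psi_0=0$, a contradiction. Thus $P=0$, and almost every $\nu_\theta$ is a point mass.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The measure $\mu$ is mixing, and so is ergodic under $\Lambda$. By Proposition \ref{prop:connected} and Theorem \ref{thm:injective}, the map $\pi$ is an isomorphism onto $(X_f,\pi_*\mu,\alpha_f)$. Hence $\pi_*\mu$ has entropy $\mahler(f)$. Since Haar measure is the only invariant measure on $X_f$ with this entropy, $\pi_*\mu=\mu_f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:basis}]
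The dual group of $X_f$ is $\ZZ[x^{\pm1},y^{\pm1}]/\langle f\rangle$, and the stated functions are the characters of $X_f$ composed with $\pi$. No nonzero element of $\ZZ[x^{\pm1}]$ is divisible by $f$. So all nontrivial joint Fourier coefficients of the variables $t(k,0)\bmod1$ vanish.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:group}]
Transport the group law of $X_f$ by $\pi^{-1}$. The $\Lambda$-periodic points of $X_f$ are given by $\theta_{\bn}=\vartheta_{\chi(\bn)}$, where $\vartheta_0+\vartheta_1+\vartheta_2=0$. They form a two-dimensional torus, and translation by this torus is the required action.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Let $B$ be a square in $\ZZ^2$, and let $\partial B$ be its outermost layer. Put $\eta(\bfm)=(\om_{\bfm},\lfloor t(\bfm)\rfloor)$. We claim that, off a null set, $\pi(\om)$ and $\eta|_{\partial B}$ determine $\om|_B$.

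Suppose that these data agree for $\om$ and $\om'$. Then the splitting $D$ in \eqref{eqn:D} vanishes on $\partial B$. Let $\om''$ equal $\om'$ on $B$ and $\om$ elsewhere. Every triple $\{\bn,\bn+\bs_1,\bn+\bs_2\}$ either lies in $B$ or misses $B\smallsetminus\partial B$. So $\om''$ is a tiling, and $1_BD$ is a finitely supported splitting of $(\om,\om'')$. Lemma \ref{lem:divcurl}, applied in $\ell^2(\ZZ^2)$, shows that $\sum_{\bfm}E(\bfm)=0$ for this splitting, which is therefore tight. Its strands are finite, and so by Lemma \ref{lem:strands}(2) there are none. Hence $\om''=\om$, proving the claim.

Since $t$ is integrable, $\eta(\bzero)$ has finite Shannon entropy. The conditional entropy of $\om|_B$ given $\pi(\om)$ is therefore $O(|\partial B|)$. So $\nu$ has zero entropy relative to $\pi$, and the Abramov--Rokhlin formula \cite{WZ} gives $\h(\nu)=\h(\pi_*\nu)$.
\end{proof}

\section{Remarks and Questions}\label{sec:questions}

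\subsection{Other slopes}
We have proved injectivity for $\mu=\mu_{1/3,1/3}$. For the other Gibbs measures we know only that no entropy is lost. The proof of Proposition \ref{prop:connected} uses maximality of entropy, and does not apply to them.

\begin{question}
For which $(r,s)$ is $\pi$ one-to-one on a set of full $\mu_{r,s}$-measure? Can the measures $\pi_*\mu_{r,s}$ be described in terms of $X_f$ alone?
\end{question}

\subsection{Other dimer models}
Our argument is special to the unweighted hexagonal lattice. Proposition \ref{prop:coding} needs $xy-1$ to vanish at the zeros of $f$ on $\SSS^2$, and the last step in the proof of Theorem \ref{thm:injective} needs a translation that permutes the colors.

\begin{question}
Consider a periodic planar bipartite dimer model with positive integer weights, whose characteristic polynomial vanishes at points of infinite order in $\SSS^2$. Is it isomorphic to the algebraic action defined by its Kasteleyn matrix, or to a quotient of that action, by a map that is linear in the dimer variables?
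\end{question}

\subsection{Inverting the map}
Theorem \ref{thm:main} shows that almost every point of $X_f$ determines a tiling, but gives no procedure for finding it. Nor does it describe in combinatorial terms the sum of two tilings, or the torus action in Corollary \ref{cor:group}.

\begin{question}
Is $\pi^{-1}$ continuous on a set of full Haar measure? How large a square of coordinates of $\pi(\om)$ is needed to predict $\om_{\bzero}$ with error probability at most $\varepsilon$?
\end{question}

\end{document}
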